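\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sD}{\mathsf D}
\newcommand{\sh}{\mathsf h}
\newcommand{\sw}{\mathsf w}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\title{Arctic curves of the $T$-system with Slowly Varying Initial Data}
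\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study solutions of the $T$-system, or octahedron recurrence, whose initial data vary smoothly on the macroscopic scale $N$. The corresponding dimer models include the Aztec diamond with weights given by two smooth functions of two variables, with no periodicity or product structure. Such a solution is governed by the dispersionless equation $e^{F_{tt}}=e^{F_{xx}}+e^{F_{yy}}$, which defines a curved Lorentzian metric. Assuming only that $F$ stays smooth, we prove that the arctic curves on all stepped surfaces are sections of one light cone of this metric, and that the dimers are frozen beyond distance $N^{1/3+\varepsilon}$ from the cone. The limit shape is an action integral along time-like rays issued from the apex. On every smooth space-like surface, the height fluctuations converge to the Gaussian free field on the space of these rays. The proofs use neither Kasteleyn matrices nor generating functions.
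\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The $T$-system is a nonlinear evolution equation for a function on a three-dimensional lattice. By a theorem of Speyer \cite{Spe}, each value of a solution is the partition function of a dimer model, on a graph read off from the stepped surface that carries the initial data. Flat data give the Aztec diamond \cite{EKLP}, and data on slanted planes give the pinecones of \cite{BPW}. Large dimer models of this kind have frozen corners, separated from a liquid region by an arctic curve \cite{JPS}. For periodic weights the limit shape solves a variational problem \cite{CKP,KO}, and Kenyon and Okounkov predicted that the fluctuations form a Gaussian free field in a complex structure determined by that shape.

Di Francesco and Soto-Garrido \cite{DFS}, and then Di Francesco and Vu \cite{DFV}, derived arctic curves from the $T$-system itself. The dimer density obeys the linearized recurrence. For special solutions this recurrence has periodic coefficients, so the density has a rational generating function whose singularities give the curve. In \cite{DFV} one solution is also viewed from many different planes. For the uniform solutions the resulting curves are sections of one quadratic cone. The authors expect such a ``holographic principle'' to hold more widely, and suggest that the cone is the phase boundary of a three-dimensional statistical model \cite[Section 7.2]{DFV}.

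Periodic weights are now well understood. Arctic curves and limit shapes were obtained in \cite{BB,Bob,BdT} for the Aztec diamond and in \cite{BBG} for a large family of other graphs, and fluctuations in \cite{BN}. The inverse Kasteleyn formula of \cite{BdT} holds for arbitrary weights, but its asymptotic analysis is carried out on a fixed spectral curve. The Gaussian free field has also been established for Schur processes \cite{CJY,BG,BPZ}, whose weights depend on functions of one variable, and for uniform lozenge tilings of polygons \cite{BGG,Hua}. Other non-periodic models that have been analyzed are exactly solvable as well, such as the Gamma-distributed weights of \cite{DVP} and the slowly varying rapidities of \cite{Ste}. We know of no determination of the arctic curve or of the fluctuations for generic weights that vary smoothly in both directions.

The aim of this paper is to treat such weights. To describe the result in the simplest case, let $a,b$ be smooth functions on $\R^2$. Give a domino tiling of the Aztec diamond of order $N$, with height function $h$, a probability proportional to
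\begin{equation}\label{weights}
\prod_{f}\mathsf X_f^{\,h_f},\qquad \log \mathsf X_{i,j}=(-1)^{i+j+N}\,a\big(\tfrac iN,\tfrac jN\big)+\tfrac1N\, b\big(\tfrac iN,\tfrac jN\big).
\end{equation}
Thus $a$ is a local bias between horizontal and vertical dominoes, and $b$ is a local volume weight. We use them as Cauchy data for a quasilinear wave equation:
\begin{equation}\label{Yeq}
\ell_{tt}=(L\ell_x)_x+(R\ell_y)_y,\qquad L=1-R=\frac1{1+e^{-\ell}},\qquad \ell|_{t=1}=a,\quad \ell_t|_{t=1}=2b .
\end{equation}
Our only hypothesis is that \eqref{Yeq} has a smooth solution in the pyramid
$$\cP=\{(x,y,t):\ |x|+|y|\le t\le 1\}.$$
This is an open condition on $(a,b)$. It holds for constant $a,b$, for explicit families of large data, and for arbitrary $a,b$ on every sufficiently small macroscopic sub-diamond. Under it we prove the following.
\begin{itemize}
\item The arctic curve is the section at $t=1$ of the light cone of the origin for the metric $dt^2-dx^2/L-dy^2/R$. This cone never develops caustics (Theorem \ref{cone}).
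\item The limit shape is an explicit integral along a family of time-like rays that fill the cone (Theorem \ref{LLN}).
\item The tiling is frozen beyond $N^{1/3+\varepsilon}$ lattice steps from the curve, except with probability smaller than any power of $N$ (Theorem \ref{frozen}).
\item The fluctuations converge to the Gaussian free field. The uniformizing coordinate of a point is the initial direction of the ray that reaches it (Theorem \ref{GFF}).
\end{itemize}
These are statements about one three-dimensional random height function, whose restriction to each stepped surface is the corresponding dimer model. The same cone, the same limit shape and the same covariance kernel therefore serve for Aztec diamonds, pinecones and curved surfaces. This proves the holographic principle for all slowly varying solutions and extends it to fluctuations.

The starting point is that Speyer's formula makes the $T$-system polynomially stable, so that formal expansions in $1/N$ are true expansions. That consistency and stability give convergence to smooth solutions is Strang's principle \cite{Str}. Deriving a central limit theorem from a small change of the weights follows Johansson \cite{Joh98}. The three-dimensional model is Propp's generalized domino shuffling \cite{Pro}. Its hydrodynamics for periodic weights was studied in \cite{Zha,CT}, its relation to limit shapes in \cite{BT}, and discrete wave equations attached to it appear in \cite{DFS,CR}. The transport of a complex slope along characteristics goes back to \cite{KO,BF}. Our rays come from the dispersionless Lax representation of the Hirota equation \cite{TT}, whose geometry is studied in \cite{FK}.

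The paper is organized as follows. Section 2 recalls the dimer interpretation and derives some exact identities. Section 3 constructs slowly varying solutions. Section 4 studies the rays and the light cone. Section 5 proves the arctic phenomenon and gives examples. Section 6 treats the fluctuations. Section 7 discusses what remains open.

\section{$T$-system and dimers}

\subsection{General setting}
Call $(i,j,k)\in\Z^3$ even or odd according to the parity of $i+j+k$, and call $k$ its level. Put $q^\pm=q\pm(0,0,1)$ and
$$A_xg(q)=\sum_\pm g(q\pm(1,0,0)),\quad A_yg(q)=\sum_\pm g(q\pm(0,1,0)),\quad A_tg(q)=g(q^+)+g(q^-),$$
and let $D=A_x-A_y$. A positive function $T=e^U$ on even points solves the $T$-system if, at odd points $q$,
\begin{equation}\label{Tsys}
e^{A_tU}=e^{A_xU}+e^{A_yU}.
\end{equation}
We then set $L_q=e^{A_xU-A_tU}=(1+e^{-DU})^{-1}$ and $R_q=e^{A_yU-A_tU}=1-L_q$. The equation is invariant under even translations and under $k\to-k$. We place the apex at the origin and the initial data \emph{above} it.

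A stepped surface is a function $\kappa:\Z^2\to\Z$ with $\kappa(i,j)\equiv i+j \pmod 2$ that changes by $\pm1$ between neighbors. Let $\kappa_0(i,j)=|i|+|j|$. A \emph{section} is a stepped surface $\kappa\ge\kappa_0$ that equals $\kappa_0$ outside a finite set. Initial data on a stepped surface $\mathbf k$ above the origin determine $T_0$ through the section $\max(\mathbf k,\kappa_0)$. If $\mathbf k$ takes only the values $k$ and $k+1$, we speak of the flat section of order $k$.

We identify $f\in\Z^2$ with the even point $(f,\kappa(f))$ and call it a \emph{face}. It is \emph{active} if $\kappa(f)>\kappa_0(f)$. Let $Q_\kappa$ be the set of odd points strictly between $\kappa_0$ and $\kappa$. The \emph{mutation} at $q$ raises a local minimum of a section from $q^-$ to $q^+$. Performing the mutations at all $q\in Q_\kappa$, in order of increasing level, turns $\kappa_0$ into $\kappa$.

\subsection{Solution as a partition function, and a three-dimensional model}
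In each unit square on which $\kappa$ takes three values, draw the diagonal joining the two corners of equal level. The dual of this tessellation is Speyer's bipartite graph. A \emph{height function} on $\kappa$ is a function $h$, equal to $h_0=(|j|-|i|)/4$ outside a finite set, such that along each edge of the tessellation
\begin{equation}\label{heights}
\begin{gathered}
h(p+(\pm1,0,1))-h(p)=d-\tfrac14,\qquad h(p+(0,\pm1,1))-h(p)=\tfrac14-d,\\
h(p+(0,\pm1,1))-h(p+(\pm1,0,1))=d-\tfrac12,
\end{gathered}
\end{equation}
with some $d\in\{0,1\}$ depending on the edge. The last rule is for diagonals, $p$ being the lowest corner of the square. Each cell of the tessellation has exactly one edge with $d=1$, so these edges form a dimer configuration. On the flat section of order $k$ this is a domino tiling of the Aztec diamond of order $k$.

Let $n_f$ be the number of edges at $f$ with $d=1$, and put $\rho_f=\frac12\deg f-1-n_f$, so that $|\rho_f|\le3$. For any function $V$ on even points, define
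$$Z_\kappa(V)=\sum_h\exp\Big(\sum_f\rho_f(h)V_f\Big).$$
The identity in the next theorem is due to Speyer \cite{Spe}, and the coupling is generalized shuffling \cite{Pro}. We include a proof because its formulas are needed later.

\begin{thm}\label{speyer}
Let $T=e^U$ solve \eqref{Tsys}. Then $Z_\kappa(U)=T_0$ for every section $\kappa$. There is a random function $h$ on the even points of $\{|i|+|j|\le k\}$ whose restriction to every section $\kappa$ has the dimer law $T_0^{-1}\prod_fT_f^{\rho_f(h)}$.
\end{thm}

\begin{proof}
On $\kappa_0$, moving away from the axes, the increments of a height function are at least those of $h_0$ along rows and at most those of $h_0$ along columns. So $h_0$ is the only height function. It has $\rho_f=1$ at the origin and $\rho_f=0$ elsewhere, and hence weight $T_0$.

Consider a mutation at $q$, and the four neighbors of $q$ on its own level. Two consecutive ones have heights differing by $\pm\frac12$, whether or not a diagonal joins them, and the mutation adds or removes each of these four diagonals. Thus $Dh(q)\in\{-1,0,1\}$. Given these four heights, \eqref{heights} leaves the following possibilities.
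\begin{itemize}
\item If $Dh=0$, both $h(q^\pm)$ are determined, and $A_th=A_xh=A_yh$.
\item If $Dh=-1$, then $h(q^-)$ is determined, and $h(q^+)$ has two possible values, given by $A_th=A_xh$ and $A_th=A_yh$.
\item If $Dh=1$, the same holds with $q^+$ and $q^-$ exchanged.
\end{itemize}
Counting edges gives $\rho_{q^-}=-Dh$ before the mutation and $\rho_{q^+}=Dh$ after it. Let $p=q\pm(1,0,0)$. Adding or removing the diagonal from $p$ to $p'$ changes $\rho_p$ by $h(p')-h(p)$, and the edge from $p$ to the mutated face contributes $2h(p)-A_th$. So $\rho_p$ increases by $A_yh-A_th$. Likewise $\rho$ increases by $A_th-A_xh$ at $q\pm(0,1,0)$. For any $V$, the sum $\sum_f\rho_fV_f$ therefore increases by
\begin{equation}\label{increment}
(A_yh-A_th)(A_xV-A_tV)+(A_th-A_xh)(A_yV-A_tV).
\end{equation}
For $V=U$, the weight is multiplied by $L_q^{A_yh-A_th}R_q^{A_th-A_xh}$. This factor is $1$ in the first case, $L_q$ or $R_q$ in the second, and $1/L_q$ or $1/R_q$ in the third. Since $L_q+R_q=1$, the partition function is unchanged.

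Now attach an independent coin to each odd point. Start from $h_0$ and define $h(q^+)$ level by level, choosing $A_th=A_xh$ with probability $L_q$ when $Dh(q)=-1$. By the above, each mutation carries the dimer law to the dimer law. The function obtained does not depend on the order of the mutations.
\end{proof}

By \eqref{heights}, $h$ has bounded increments, $h-h^\pm$ takes integer values, and
\begin{equation}\label{minmax}
h^-:=\tfrac{|j|}2-\tfrac k4\ \le\ h\ \le\ \tfrac k4-\tfrac{|i|}2=:h^+ ,
\end{equation}
with equality on $\kappa_0$. (Start from $(0,j,|j|)$ or $(i,0,|i|)$, and take steps $(\pm1,0,1)$ or $(0,\pm1,1)$ respectively.) On the flat section of order $N$, the dimer law is proportional to $\prod_f \mathsf X_f^{h_f}$ with
\begin{equation}\label{faceweights}
\log \mathsf X_f=DU(f,N+1)\ \text{ if }\kappa(f)=N,\qquad \log \mathsf X_f=-DU(f,N)\ \text{ if }\kappa(f)=N+1 .
\end{equation}

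\begin{lemma}[Stability]\label{stab}
For any $V$, let $r_q=A_tV-\log(e^{A_xV}+e^{A_yV})$. Then
$$|\log Z_\kappa(V)-V(0)|\le\sum_{q\in Q_\kappa}|r_q|,\qquad |\log Z_\kappa(V)-\log Z_\kappa(V')|\le3\sum_f|V_f-V'_f| ,$$
where the last sum runs over the origin, the active faces and their neighbors.
\end{lemma}

\begin{proof}
Subtracting $r_q$ from $V(q^-)$ makes \eqref{Tsys} exact at $q$, so that the mutation at $q$ preserves the partition function. Since $|\rho_{q^-}|\le1$, this subtraction changes $\log Z$ by at most $|r_q|$. The second bound follows from $|\rho_f|\le3$, since $\rho_f=0$ at all other faces.
\end{proof}

\subsection{The discrete wave equation}
The linearization of \eqref{Tsys} and its adjoint are
$$\Box_Tg=A_tg-LA_xg-RA_yg,\qquad \Box_T^*w=A_tw-A_x(Lw)-A_y(Rw).$$
Writing $\Box_T=A_t-A_y-LD=A_t-A_x+RD$, we see that $D\Box_T=\Box_T^*D$. The expression \eqref{increment} equals $Dh\,\Box_TV-DV\,\Box_Th$. Hence, on any section,
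\begin{equation}\label{tilt}
\sum_f\rho_f(h)V_f=V(0)+\sum_{q\in Q_\kappa}\big(Dh\,\Box_TV-DV\,\Box_Th\big)(q).
\end{equation}

Let $w$ be a function on odd points, and let $g$ be a function on even points that vanishes on $\kappa_0$. Write $w_f=w(f^-)$ for a face $f$. Collecting the coefficient of each value of $g$ gives Green's identity
\begin{equation}\label{green}
\sum_{Q_\kappa}w\,\Box_Tg=\sum_{\kappa_0<k<\kappa}g\,\Box_T^*w+\sum_{f\text{ active}}\chi_fg_f,\qquad \chi_f=w_f-\sum_{f'}c_{ff'}\,w_{f'} .
\end{equation}
Here $f'$ runs over the neighbors of $f$ in $\Z^2$ with $\kappa(f')>\kappa(f)$. The coefficient $c_{ff'}$ is the value at $(f')^-$ of $L$ if the edge $ff'$ is horizontal, and of $R$ if it is vertical.

The next lemma is a forward--backward martingale decomposition, in the manner of \cite{LZ}.

\begin{lemma}\label{noise}
We have $\E\,\Box_Th(q)=0$ for $q\in Q_\kappa$, and $\E\big(\sum_{Q_\kappa}c_q\Box_Th(q)\big)^2\le4\sum c_q^2$ for all real $c_q$.
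\end{lemma}

\begin{proof}
Order the mutations. The restrictions of $h$ to the successive sections form a Markov chain. We have $|\Box_Th|\le1$, and $\Box_Th=0$ when $Dh=0$. The variables $\Box_Th(q)\mathbf 1_{Dh(q)=-1}$ are martingale differences by construction. If $Dh(q)=1$, the weight ratio found above shows that $A_th=A_xh$ has conditional probability $L_q$ given the later section. So the variables $\Box_Th(q)\mathbf 1_{Dh(q)=1}$ are martingale differences for the reversed chain. Each of the two families is therefore centered and orthogonal.
\end{proof}

Let $\hat h=\E h-h^+$ for $|i|+|j|\le k$, and $\hat h=0$ elsewhere. The lemma gives
\begin{equation}\label{meanwave}
\Box_T\hat h(q)=-L_q\,\mathbf 1\{i=0,\ |j|<k\}.
\end{equation}
This also holds at odd points with $|i|+|j|>k$, where all six values of $\hat h$ vanish.

\section{The case of slowly varying initial data}

\subsection{The dispersionless equation}
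Substituting $U(p)=N^2F(p/N)$ in \eqref{Tsys} gives, at leading order,
\begin{equation}\label{dH}
e^{F_{tt}}=e^{F_{xx}}+e^{F_{yy}} .
\end{equation}
By a \emph{smooth solution on $\cP$} we mean a function $F\in C_c^\infty(\R^3)$ that satisfies \eqref{dH} on $\cP$. We put $\sD=\partial_x^2-\partial_y^2$, $\ell=\sD F$, $L=1-R=(1+e^{-\ell})^{-1}$, and
$$\Box u=u_{tt}-Lu_{xx}-Ru_{yy},\qquad \Box^*\sw=\sw_{tt}-(L\sw)_{xx}-(R\sw)_{yy}.$$
As in the discrete case, $\sD\Box=\Box^*\sD$. Equation \eqref{dH} is equivalent to each of
\begin{equation}\label{twoforms}
F_{tt}-F_{yy}=\log(1+e^{\ell}),\qquad F_{tt}-F_{xx}=\log(1+e^{-\ell}).
\end{equation}
Applying $\partial_x^2$ to the first and $\partial_y^2$ to the second shows that $\ell$ solves the wave equation in \eqref{Yeq}.

The characteristic metric of $\Box$ is
\begin{equation}\label{metric}
dt^2-\frac{dx^2}{L}-\frac{dy^2}{R}.
\end{equation}
Causal curves will be directed towards increasing $t$. Since $L+R=1$, they satisfy $|\dot x|+|\dot y|\le1$, and the four lateral faces of $\cP$ are null. For the same reason, a graph $t=\sigma(x,y)$ is space-like whenever
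\begin{equation}\label{spacelike}
\sup\max(|\sigma_x|,|\sigma_y|)<1 .
\end{equation}
We use two standard facts about Cauchy problems on such graphs \cite[Chapter VI]{Hor}.
\begin{enumerate}
\item[(P1)] For $\Box$ and $\Box^*$, smooth data and sources give unique smooth solutions. These obey energy estimates in all Sobolev norms, and their supports propagate along causal curves.
\item[(P2)] For \eqref{dH}, with or without a smooth source, smooth solutions exist for short times and are unique. On a compact region they persist under small perturbations of the data, and depend smoothly on parameters. In particular, a smooth solution on $\cP$ extends to a slightly taller pyramid.
\end{enumerate}

\subsection{Slowly varying solutions}

\begin{defn}
For each $N$, let $T^N=e^{U}$ solve \eqref{Tsys} on the even points with $|i|+|j|\le k\le N+1$. The family is \emph{slowly varying with profile $F$} if there are $F^{(0)}=F,F^{(1)},\dots$ in $C_c^\infty(\R^3)$ such that, for every $M$ and uniformly in $p$,
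$$U(p)=\sum_{m\le M}N^{2-m}F^{(m)}(p/N)+O(N^{1-M}).$$
\end{defn}

The profile is then a smooth solution on $\cP$. Moreover $L_q$ has a complete expansion in powers of $1/N$ with smooth coefficients, whose leading term is $L(q/N)$.

\begin{thm}\label{expansion}
Prescribe $U=N^2\mathsf f^N(i/N,j/N)$ on level $N$ and $U=(N^2\mathsf f^N+N\mathsf g^N)(i/N,j/N)$ on level $N+1$. Assume that $\mathsf f^N$ and $\mathsf g^N$ have complete uniform expansions in powers of $1/N$, with smooth coefficients and leading terms $\mathsf f,\mathsf g$. If there is a smooth solution $F$ on $\cP$ with $F=\mathsf f$ and $F_t=\mathsf g$ at $t=1$, then the solutions of \eqref{Tsys} with these data are slowly varying with profile $F$.
\end{thm}

\begin{proof}
Let $V=\sum_{m\le M}N^{2-m}F^{(m)}(\cdot/N)$, and expand the residual $r_q$ of Lemma \ref{stab} by Taylor's formula at $q/N\in\cP$. The constant term vanishes by \eqref{dH}. The coefficient of $N^{-m}$ is $\Box F^{(m)}$ minus a smooth function of derivatives of $F^{(0)},\dots,F^{(m-1)}$. Matching the data on the two levels prescribes $F^{(m)}$ and $F^{(m)}_t$ at $t=1$ in terms of earlier terms. By (P1) we can solve for the $F^{(m)}$ one after another, and cut them off away from $\cP$. Then $r_q=O(N^{-M-1})$, and $V$ differs from the data by $O(N^{1-M})$.

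Now apply Theorem \ref{speyer} and Lemma \ref{stab} with the apex at $p$, and with the section formed by levels $N$ and $N+1$. There are $O(N^3)$ mutations and $O(N^2)$ faces, so $U(p)-V(p)=O(N^{3-M})$. As $M$ is arbitrary, the theorem follows.
\end{proof}

\begin{cor}\label{aztec}
Suppose that \eqref{Yeq} has a smooth solution $\ell$ on $\cP$. Then there is a slowly varying family with $\sD F=\ell$ on $\cP$ whose law on the flat section of order $N$ is \eqref{weights}, up to a factor $1+O(N^{-M})$ for every $M$.
\end{cor}

\begin{proof}
The operator $\sD$ maps $C^\infty(\R^2)$ onto itself. Choose $\mathsf f,\mathsf g$ with $\sD\mathsf f=a$ and $\sD\mathsf g=2b$, and solve the linear equation $F_{tt}-F_{yy}=\log(1+e^\ell)$ with these Cauchy data. By \eqref{Yeq}, the function $\sD F-\ell$ is annihilated by $\partial_t^2-\partial_y^2$ on $\cP$, and it has zero Cauchy data. So it vanishes on $\cP$, and $F$ solves \eqref{dH} there.

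On functions of $(i/N,j/N)$, the operator $N^2D$ expands as $\sD+O(N^{-2})$. Solving order by order and using Borel's lemma, we find $\mathsf f^N,\mathsf g^N$ with $N^2D\mathsf f^N=a-b/N$ and $N^2D\mathsf g^N=2b$ to all orders. Now use \eqref{faceweights} and Theorem \ref{expansion}.
\end{proof}

The factor $1+O(N^{-M})$ affects none of the results below.

\section{The arctic cone}

In this section $F$ is any smooth solution on $\cP$. No probability is involved.

\subsection{Rays}
Introduce the coordinates
$$x_1=\tfrac12(t-x+y),\qquad x_2=\tfrac12(x+y-t),\qquad x_3=\tfrac12(t+x-y),$$
and put $x_0=x_1+x_2+x_3$. The lateral faces of $\cP$ lie in the planes $x_i=0$, $0\le i\le3$. We have $\partial_1=\partial_y+\partial_t$, $\partial_2=\partial_x+\partial_y$ and $\partial_3=\partial_x+\partial_t$. Denoting these derivatives by subscripts, we have on $\cP$
$$L=e^{F_{23}-F_{13}},\qquad R=e^{F_{12}-F_{13}},\qquad \Box=\partial_1\partial_3-L\,\partial_2\partial_3-R\,\partial_1\partial_2 ,$$
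and consequently
\begin{equation}\label{theta}
\theta:=R\,\ell_1\,dx_1-L\,\ell_3\,dx_3=(\partial_1\log L)\,dx_1+(\partial_3\log R)\,dx_3=F_{123}\,dx_0-dF_{13}.
\end{equation}
Let $(\alpha_1,\alpha_2,\alpha_3)=(-R,0,L)$, and let $\HH$ be the upper half-plane. On $\cP\times\HH$, with $\zeta$ the coordinate on $\HH$, define the complex one-forms
$$\lambda=\sum_{i=1}^3\log(\zeta-\alpha_i)\,dx_i+F_{13}\,dx_0,\qquad \varpi=\sum_{i=1}^3\frac{dx_i}{\zeta-\alpha_i},\qquad \mu=d\zeta-(\partial_2L)\,dx_2-\zeta\,\theta .$$

\begin{lemma}\label{lax}
We have $d\lambda=\mu\wedge\varpi$.
\end{lemma}

\begin{proof}
For each $i$, the form $d\alpha_i-(\partial_2L)dx_2-\alpha_i\theta$ is a multiple of $dx_i$. Hence
$$(d\zeta-d\alpha_i)\wedge dx_i=\big(\mu+(\zeta-\alpha_i)\theta\big)\wedge dx_i .$$
Dividing by $\zeta-\alpha_i$ and summing gives $d\lambda=\mu\wedge\varpi+(\theta+dF_{13})\wedge dx_0$. The last term vanishes by \eqref{theta}.
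\end{proof}

Put $\Lambda=|\zeta|^2+LR$, and let $\cV$ be the vector field
\begin{equation}\label{rays}
\begin{gathered}
\dot x_1=\frac{L|\zeta+R|^2}{\Lambda},\qquad \dot x_2=-\frac{|\zeta|^2}{\Lambda},\qquad \dot x_3=\frac{R|\zeta-L|^2}{\Lambda},\\
\dot\zeta=(\partial_2L)\,\dot x_2+\zeta\,(R\,\ell_1\dot x_1-L\,\ell_3\dot x_3).
\end{gathered}
\end{equation}
It satisfies $\dot t=1$, $\dot x_0=LR/\Lambda$ and $\varpi(\cV)=\mu(\cV)=0$. It is smooth for $\zeta$ in the whole Riemann sphere and commutes with complex conjugation. So its flow preserves $\HH$ and the real circle $\hat\R=\R\cup\{\infty\}$. In the original coordinates,
\begin{equation}\label{velocity}
\dot x=L(A-RB),\quad \dot y=R(A+LB),\qquad A=\frac{LR-|\zeta|^2}{\Lambda},\quad B=\frac{2\re\zeta}{\Lambda}.
\end{equation}
Thus $\zeta\mapsto(\dot x,\dot y)$ is the projection of a round sphere to its equatorial plane, followed by an invertible linear map. Also $1-\dot x^2/L-\dot y^2/R=4LR(\im\zeta)^2/\Lambda^2$. The velocity is therefore time-like for $\zeta\in\HH$ and null for $\zeta\in\hat\R$.

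The \emph{ray} of direction $\omega=\xi+\mathrm i\eta$ is the trajectory $\Phi(\omega,t)=(\gamma(\omega,t),\zeta(\omega,t))$ of $\cV$ that starts at the origin with $\zeta=\omega$. Substitution in \eqref{rays} shows that each of the conditions $\zeta=-R,\,0,\,L,\,\infty$ is preserved by the flow. The four corresponding \emph{turning rays} lie in the faces $x_1=0$, $x_2=0$, $x_3=0$, $x_0=0$ respectively, and avoid the edges of the pyramid for $t>0$. All other rays avoid the lateral faces for $t>0$.

By Lemma \ref{lax} and Cartan's formula, the flow preserves $\mu\wedge\varpi$. It therefore preserves the kernel of this form in the complexified tangent space, which is $\ker\mu\cap\ker\varpi$. At $t=0$ this kernel contains $\partial_{\bar\omega}\Phi$. Hence, for all $t$,
\begin{equation}\label{holo}
\varpi(\partial_{\bar\omega}\Phi)=\mu(\partial_{\bar\omega}\Phi)=0 .
\end{equation}

\subsection{Absence of caustics}
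Let $\cL=\gamma(\HH\times(0,1])$.

\begin{thm}\label{cone}
\begin{enumerate}
\item For $0<t\le1$, the map $\gamma(\cdot,t)$ is a homeomorphism from $\HH\cup\hat\R$ onto a closed domain in the square $|x|+|y|\le t$, and an orientation-preserving diffeomorphism on $\HH$. The boundary of this domain is a smooth Jordan curve that touches each side of the square once.
\item The surface $\gamma(\hat\R\times(0,1])$ is the light cone of the origin for the metric \eqref{metric}. A causal curve that meets $\overline\cL$ remains in $\overline\cL$ up to time $1$.
\end{enumerate}
\end{thm}

\begin{proof}
By (P2) we may assume that $F$ solves \eqref{dH} on a slightly taller pyramid, so that $t$ ranges over an open interval containing $(0,1]$. On a slice $t=\mathrm{const}$ use the coordinates $X=x_2$, $Y=x_1$, for which $dX\wedge dY=\frac12dx\wedge dy$. There
$$\varpi=\frac{dX+z\,dY}{\zeta},\qquad z=-\frac{R}{\zeta+R}-\frac{L}{\zeta-L}.$$
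The map $\zeta\mapsto z$ preserves each half-plane and is unramified on $\hat\R$. Regard $X,Y,z$ as functions of $\omega$. By \eqref{holo}, conjugation and continuity,
\begin{equation}\label{beltrami}
X_{\bar\omega}+z\,Y_{\bar\omega}=0
\end{equation}
on the whole sphere. Near a point where $z=\infty$ we replace $(X,Y,z)$ by $(Y,-X,-1/z)$, and near $\omega=\infty$ we use the coordinate $-1/\omega$. (Systems of the form \eqref{beltrami} are familiar for periodic dimers; see \cite{ADPZ}.)

Thus $\bar\partial\gamma(\cdot,t)$ is a section of a complex line bundle over the sphere, represented locally by $Y_{\bar\omega}$. Its zeros are the points where $d\gamma(\cdot,t)=0$. It does not vanish identically on $\HH$ or on $\hat\R$, because the turning rays $\zeta=0$ and $\zeta=\infty$ lie on opposite faces. We show that it has no zeros at all.

\smallskip
\emph{Step 1: the bundle has degree zero.} As $t\to0$, the section $t^{-1}\bar\partial\gamma$ tends to $\bar\partial$ of the velocity map \eqref{velocity}. That map has nonzero differential everywhere. So the degree is zero for small $t$, and hence for all $t$.

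\smallskip
\emph{Step 2: non-real zeros have negative index.} Apply $\partial_\omega$ to \eqref{beltrami} and take imaginary parts. Since $X$ and $Y$ are real,
\begin{equation}\label{elliptic}
(\im z)\,Y_{\omega\bar\omega}+\im(z_\omega Y_{\bar\omega})=0 .
\end{equation}
Off $\hat\R$ this gives $|\partial_{\bar\omega}Y_\omega|\le C|Y_\omega|$ locally. By the similarity principle \cite[Chapter III]{Vek}, such a function is locally a holomorphic function times a nonvanishing continuous one. So the zeros of $Y_\omega$ are isolated and have positive index. Those of $Y_{\bar\omega}=\overline{Y_\omega}$ have negative index.

\smallskip
\emph{Step 3: for almost every $t$, real zeros have index $-1$.} Consider a real zero, and translate it to $\omega=0$. There $d\gamma=0$, so $\zeta_{\bar\omega}=0$ by \eqref{holo}. Also $\zeta_\omega\ne0$, because $\Phi(\cdot,t)$ is an immersion. Since $Y$ is even in $\eta$ and $z(\bar\omega)=\overline{z(\omega)}$, we have
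$$z=z_0+m\,\omega+O(|\omega|^2),\qquad Y=Y_0+\tfrac12(c_1\xi^2+c_2\eta^2)+O(|\omega|^3),$$
with $z_0,m$ real and $m\neq0$. The linear terms of \eqref{elliptic} give $c_1+3c_2=0$. If $c_1\ne0$, then $Y_{\bar\omega}=\frac12(c_1\xi+\mathrm ic_2\eta)+\cdots$ has an isolated zero of index $-1$.

On $\hat\R$ our section is $\frac12\partial_\xi\gamma$, which takes values in a real line bundle. At a zero, $\partial_t\partial_\xi\gamma$ is $\zeta_\xi$ times the derivative of the velocity \eqref{velocity} along $\hat\R$. This is nonzero. So the section is transverse to zero as a function of $(\xi,t)$. By Sard's theorem, for almost every $t$ all its zeros on $\hat\R$ are simple, which means $c_1\neq0$.

\smallskip
\emph{Step 4: there are no zeros.} For almost every $t$ all zeros are isolated, their indices are negative, and the indices sum to zero. So there are none. Now let $t$ be arbitrary. A non-real zero has nonzero index and would persist for nearby times, which is impossible. At a real zero the section changes sign as time crosses $t$, while at some other point of $\hat\R$ it keeps its sign. By the intermediate value theorem there would be real zeros for a whole interval of times, which is again impossible.

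\smallskip
\emph{Step 5: injectivity.} By \eqref{beltrami}, the Jacobian of $\omega\mapsto(X,Y)$ on $\HH$ is $4\,\im z\,|Y_{\bar\omega}|^2>0$. The boundary curve is immersed, with $dX=-z\,dY$. So $Y$ is critical on it only where $z=\infty$, that is, at the turning rays $\zeta=-R$ and $\zeta=L$. The curve is therefore the union of two graphs $X=g_\pm(Y)$ over $0\le Y\le t$, where $g_+$ is the one traversed upwards.

A point off the curve has as many preimages in $\HH$ as its winding number. This number is $1$ where $g_-<X<g_+$, it is $-1$ where $g_+<X<g_-$, and it is $0$ elsewhere. Hence $g_-\le g_+$. The image of $\HH$ is open, so it lies in $\{g_-<X<g_+\}$. It is also connected, and its closure contains the curve. So $g_-<g_+$ on $(0,t)$. The curve is thus a Jordan curve, and $\HH$ is mapped bijectively onto its interior. It meets the sides of the square only at the turning rays. This proves (1).

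\smallskip
\emph{Step 6: causality.} For real $\zeta$, the covector $\varpi$, suitably normalized at its poles, is real. It annihilates $\partial_t\gamma$ and $\partial_\xi\gamma$, so it is conormal to the boundary of $\cL$. It is null, because $\zeta-L(\zeta+R)-R(\zeta-L)=0$. The boundary is therefore a null hypersurface, and its null curves $\gamma(\xi,\cdot)$ are geodesics. They leave the origin in all null directions.

At each boundary point, the cone of causal vectors lies on one side of the tangent plane. On the turning rays this is the side of $\cL$, and by continuity the same holds everywhere. So causal vector fields point weakly into $\overline\cL$, and causal curves cannot leave it.
\end{proof}

We write $\Omega:\cL\to\HH$ for the map $\gamma(\omega,t)\mapsto\omega$. By (1), the set $\cP\setminus\overline\cL$ has four components $\cC_{\rm S},\cC_{\rm E},\cC_{\rm N},\cC_{\rm W}$. They contain the edges of the pyramid through $(0,-1,1)$, $(1,0,1)$, $(0,1,1)$, $(-1,0,1)$. They are adjacent to the rays with $\zeta$ in $(-\infty,-R)$, $(-R,0)$, $(0,L)$, $(L,\infty)$ respectively.

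\subsection{The action}
Define $\sh$ on $\overline\cL$ by integrating along the rays:
\begin{equation}\label{shape}
\sh(\gamma(\omega,t))=\frac t4+\frac x2-\frac1\pi\int_0^t\sum_{i=1}^3\arg(\zeta-\alpha_i)\,\dot x_i\,dt',\qquad \arg\in[0,\pi].
\end{equation}
The integrand is continuous for $\zeta\in\HH\cup\hat\R$, since $\dot x_i=0$ at $\zeta=\alpha_i$ and $\dot x_0=0$ at $\zeta=\infty$. On the four real arcs the arguments are constant. So $\sh$ extends continuously to $\cP$ by
\begin{equation}\label{corners}
\sh=-\tfrac t4-\tfrac y2,\quad \tfrac t4-\tfrac x2,\quad -\tfrac t4+\tfrac y2,\quad \tfrac t4+\tfrac x2\qquad\text{on }\ \cC_{\rm S},\ \cC_{\rm E},\ \cC_{\rm N},\ \cC_{\rm W}.
\end{equation}
Let $\sh^+=t/4-|x|/2$. Put $\hat\sh=\sh-\sh^+$ on $\cP$, and $\hat\sh=0$ on the rest of $\{t\le1\}$.

\begin{lemma}\label{weak}
The function $\hat\sh$ is Lipschitz. It is the only continuous function supported in $\cP$ such that
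\begin{equation}\label{weakeq}
\int\hat\sh\;\Box^*\varphi\;dx\,dy\,dt=-\int_{\cP\cap\{x=0\}}L\,\varphi\;dy\,dt\qquad\text{for all }\varphi\in C_c^\infty(\{t<1\}).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{holo} and Lemma \ref{lax}, both $\partial_t\Phi$ and $\partial_{\bar\omega}\Phi$ lie in the kernel of $d\lambda$. So $\Phi^*\lambda$ is closed. It vanishes on $t=0$, and hence $\Phi^*\lambda=dS$ with $S=\int_0^t\lambda(\cV)\,dt'$. By Theorem \ref{cone} we may regard $S$ and $\zeta$ as smooth functions on $\cL$. Then
\begin{equation}\label{dS}
\sh=\frac t4+\frac x2-\frac1\pi\im S,\qquad S_i=\log(\zeta-\alpha_i)+F_{13}.
\end{equation}
So $\sh$ is Lipschitz, and it is $C^1$ across the light cone away from the turning rays. Moreover
$$e^{S_1}-e^{S_2}=e^{F_{12}},\qquad e^{S_2}-e^{S_3}=e^{F_{23}},\qquad e^{S_3}-e^{S_1}=-e^{F_{13}} .$$
Apply $\partial_3,\partial_1,\partial_2$ to these three equations and add. The right side vanishes by \eqref{dH}, and the left side is $e^{F_{13}}\Box S$. Thus $\Box\sh=0$ in $\cL$. The same holds trivially in the four corners. By the $C^1$ matching, it holds weakly inside $\cP$, where \eqref{weakeq} therefore holds with its right side coming from $\sh^+$.

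Near a point of a lateral face that lies on no edge and no turning ray, \eqref{corners} shows that $\hat\sh$ is a constant multiple of the positive or negative part of some $x_i$. This is annihilated by $\Box$, because the face is null. So \eqref{weakeq} holds away from finitely many curves. After one integration by parts it involves only the bounded gradient of $\hat\sh$ and first derivatives of $\varphi$. The curves can therefore be removed by cutoffs whose gradients tend to zero in $L^1$.

For uniqueness, take any $\varphi_1\in C_c^\infty(\{t<1\})$ and solve $\Box^*\varphi=\varphi_1$ with zero data at $t=1$. After cutting $\varphi$ off in $t<0$, equation \eqref{weakeq} determines $\int\hat\sh\,\varphi_1$.
\end{proof}

\section{Arctic phenomenon}

From now on $T^N$ is a slowly varying family with profile $F$, and $h$ is the random function of Theorem \ref{speyer}. All sections satisfy $Q_\kappa\subset\{k\le N\}$. Constants do not depend on $N$ or $\kappa$.

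\subsection{A variance bound}
For a function $g$ on $\Z^2$, let $\|\nabla g\|^2$ be the sum of $(g_f-g_{f'})^2$ over pairs of neighbors.

\begin{lemma}\label{variance}
Let $\mathcal A$ be a linear functional on the functions $g$ on a section $\kappa$ that vanish at inactive faces. If $|\mathcal A(g)|\le\|\nabla g\|$ for all such $g$, then $\E\,\mathcal A(h-\E h)^2\le CN$.
\end{lemma}

\begin{proof}
Let $g$ be any function on the even points between $\kappa_0$ and $\kappa$ that vanishes on $\kappa_0$. It is determined by $\beta=\Box_Tg$ on $Q_\kappa$, and $\beta$ is arbitrary. On any section, define the energy $\sum_ec_e(\nabla_eg)^2$ over the edges $e$ of $\Z^2$. Here $c_e$ is the value of $L$ (for horizontal $e$) or $R$ (for vertical $e$) at the rescaled midpoint of the lifted edge. The energy is comparable to $\|\nabla g\|^2$.

Consider a mutation at $q$ with $\beta_q=0$. Then $g(q^+)$ is the reflection of $g(q^-)$ about $\frac12(L_qA_xg+R_qA_yg)$. So the energy of the four edges at the mutated face, computed with the weights $L_q,R_q$, is preserved exactly. These weights differ from the $c_e$ by factors $1+O(1/N)$. Mutations on the same level involve disjoint edges. If $\mathcal E_k$ is the square root of the energy after the mutations of level $k$, and $\beta^{k}$ is the restriction of $\beta$ to that level, we get
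$$\mathcal E_k\le(1+C/N)\,\mathcal E_{k-1}+C\|\beta^{k}\|_{\ell^2}.$$
Hence $\|\nabla g\|\le C\sqrt N\,\|\beta\|_{\ell^2}$ on $\kappa$. It follows that $\mathcal A(g)=\sum_qc_q\Box_Tg(q)$ with $\sum c_q^2\le CN$. Apply this to $g=h-\E h$ and use Lemma \ref{noise}.
\end{proof}

\subsection{Limit shape}

\begin{thm}\label{LLN}
With $\sh$ given by \eqref{shape} and \eqref{corners},
$$\max_{p\in N\cP}\big|N^{-1}h(p)-\sh(p/N)\big|\longrightarrow0\qquad\text{in probability.}$$
\end{thm}

\begin{proof}
The functions $N^{-1}\hat h(N\,\cdot)$ are uniformly Lipschitz. Multiply \eqref{meanwave} by $N^{-2}\varphi(q/N)$ and sum by parts. This shows that every subsequential limit satisfies \eqref{weakeq}. By Lemma \ref{weak}, the limit is $\hat\sh$.

Each $p$ lies on a flat section. For $g$ supported in a box of size $O(N)$ we have the discrete Sobolev inequality $g_f^2\le C\log N\,\|\nabla g\|^2$. Lemma \ref{variance} then gives $\Var h(p)\le CN\log N$. So the convergence holds at each point. It is uniform because $h$ is Lipschitz.
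\end{proof}

By \eqref{heights} and \eqref{dS}, on a flat section the four types of dominoes have weak limiting densities in $\cL$ equal to $1/\pi$ times the angles under which $\zeta$ sees the intervals $(-\infty,-R)$, $(-R,0)$, $(0,L)$ and $(L,\infty)$. All four are positive. So $\cL$ is the liquid region.

\subsection{Frozen corners}

\begin{thm}\label{frozen}
Fix $\varepsilon>0$ and $M$. With probability $1-O(N^{-M})$, we have $h(p)=N\sh(p/N)$ at every even point $p\in N\cP$ at distance more than $N^{1/3+\varepsilon}$ from $N\overline\cL$.
\end{thm}

On every section, the dimers at such points are therefore in one of four crystalline states. This extends to level $N+1$, since $h(q^+)$ is determined when $Dh(q)=0$. For uniform weights the boundary of the frozen region fluctuates on the scale $N^{1/3}$ \cite{Joh05}, so the exponent cannot be lowered.

\begin{proof}
We treat $\cC_{\rm E}$. The other corners are identical, with $h^-$ in place of $h^+$ for $\cC_{\rm N}$ and $\cC_{\rm S}$. By \eqref{minmax} and Theorem \ref{LLN} we have $\sh\le\sh^+$. Since $\cC_{\rm E}$ is relatively open in $\cP$, \eqref{corners} then gives $\cC_{\rm E}\subset\{x>0\}$, and $\sh=\sh^+$ on $\cC_{\rm E}$.

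Assume $\varepsilon<2/3$ and put $r=N^{-2/3+\varepsilon}$. Let $p/N\in\cC_{\rm E}$ be at distance more than $r$ from $\overline\cL$. Let $k$ be the level of $p$, and $t_0=k/N$. Let $\varphi\ge0$ be a fixed smooth bump function on $\R^2$, rescaled to the disc of radius $r$ about $p/N$, with value $1$ at the center. We construct an approximate solution of $\Box_T^*w=0$ that equals $0$ on level $k$ and $\varphi(\cdot/N)$ on level $k-1$.

We have an expansion $N^2\Box_T^*\sim\Box^*+\sum_{l\ge1}N^{-l}\mathcal D_l$. Here $\mathcal D_l$ is a differential operator with smooth coefficients, of order at most $2+2\lfloor l/2\rfloor$. Take $w=N\sum_{m\le M'}N^{-m}\sw^{(m)}(\cdot/N)$, where
$$\Box^*\sw^{(m)}=-\sum_{l=1}^m\mathcal D_l\,\sw^{(m-l)} .$$
The data at $t=t_0$ are $\sw^{(m)}=0$, $\partial_t\sw^{(0)}=-\varphi$ and, for $m\ge1$,
$$\partial_t\sw^{(m)}=\sum_{l=1}^m\frac{(-1)^{l+1}}{(l+1)!}\,\partial_t^{l+1}\sw^{(m-l)} .$$
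Let $\|\cdot\|_n$ be the supremum over $0\le t\le t_0$ of the $L^2$ norms of all derivatives of order at most $n$. The energy estimate gains one derivative over the source, and $1+2\lfloor l/2\rfloor\le3l/2$ for $l\ge1$. So by induction
$$\|\sw^{(m)}\|_n\le C_{m,n}\,r^{-n-3m/2},$$
uniformly in $p$. Since $r^{-3/2}/N=N^{-3\varepsilon/2}$, Taylor's formula and Sobolev embedding show that $\Box_T^*w$, and $w-\varphi(\cdot/N)$ on level $k-1$, are both $O(N^{C-3\varepsilon M'/2})$. The exponent $C$ does not depend on $M'$.

By (P1), for $t\le t_0$ every $\sw^{(m)}$ is supported in the causal past of the disc. A causal curve from a point of $\cP$ to the disc stays in $\cP$. It ends outside $\overline\cL$, in $\cC_{\rm E}$, so by Theorem \ref{cone}(2) it lies entirely in $\cC_{\rm E}$. Hence $w$ vanishes at the points of $N\cP$ with $i=0$ and level at most $k$.

Apply \eqref{green} to $g=\hat h$ on the flat section of order $k$. Its left side vanishes by \eqref{meanwave}. We have $\chi_f=0$ on level $k+1$ and $\chi_f=w(f^-)$ on level $k$. Since $|\hat h|\le CN$, we obtain
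$$\sum_{f\text{ on level }k}\varphi(f/N)\;\E(h^+-h)(f)=O(N^{C-3\varepsilon M'/2}).$$
As $h^+-h$ is a nonnegative integer, the left side bounds the probability that $h(p)\ne h^+(p)$. Take $M'$ large and sum over the $O(N^3)$ points $p$.
\end{proof}

\subsection{Examples}

\begin{example}
For the uniform slanted solutions of \cite[Section 3]{DFV}, $\log T$ is a quadratic polynomial. They are slowly varying, and $L$ is a constant $A$. The rays are straight, and $\cL$ is the cone $x^2/A+y^2/(1-A)<t^2$ found in \cite{DFV}. Its plane sections are the arctic ellipses of the pinecones.
\end{example}

\begin{example}
If $a$ and $b$ are constant, then $\ell=a+2b(t-1)$. The liquid region at $t=1$ is the Minkowski integral of the velocity ellipses, that is, the convex set with support function
$$(\beta_1,\beta_2)\mapsto\int_0^1\sqrt{L(t)\beta_1^2+R(t)\beta_2^2}\;dt .$$
\end{example}

\begin{example}\label{simple}
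Let $a=a(x)$ be any smooth nondecreasing function. Put $c=(1+e^{-a})^{-1/2}$ and $b=\frac12ca'$. The lines $x=x_*+(1-t)c(x_*)$ do not cross for $t\le1$. Setting $\ell=a(x_*)$ on them gives $\ell_t=\sqrt L\,\ell_x$, and hence a smooth solution of \eqref{Yeq}. No smallness is needed.
\end{example}

By (P2), the theorems apply to all $(a,b)$ in a $C^\infty$ neighborhood of these examples. They also apply to $(a(\varepsilon\,\cdot),\varepsilon b(\varepsilon\,\cdot))$ for arbitrary smooth $a,b$ and all small $\varepsilon$.

\section{A holographic principle for the fluctuations}

\subsection{General principle}
Let $\Sigma$ be the graph of a smooth function $\sigma$ satisfying \eqref{spacelike}. Assume that $\sigma(0,0)>0$, and that $\sigma\le1$ wherever $|x|+|y|\le\sigma$. Let $\mathbf k$ be stepped surfaces, depending on $N$, such that
$$\tau_f:=\mathbf k(f)-N\sigma(f/N)$$
is uniformly bounded. Let $\kappa=\max(\mathbf k,\kappa_0)$, with $Q_\kappa\subset\{k\le N\}$ as before. The choice $\sigma=1$ gives the Aztec diamond, and affine $\sigma$ give pinecones.

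Each ray crosses $\Sigma$ once, transversally. So $\Omega$ restricts to an orientation-preserving diffeomorphism from $\cL_\sigma=\{(x,y):(x,y,\sigma(x,y))\in\cL\}$ onto $\HH$.

\begin{thm}\label{GFF}
For every $\phi\in C_c^\infty(\R^2)$, the random variable
$$\cX_N(\phi)=\frac1{N^2}\sum_{f\in\kappa}\phi(f/N)\,(h_f-\E h_f)$$
converges in law, with all exponential moments, to a centered Gaussian of variance
\begin{equation}\label{cov}
\frac1{2\pi^2}\int_{\cL_\sigma}\!\int_{\cL_\sigma}\phi(\mathbf x)\,\phi(\mathbf x')\,\log\left|\frac{\Omega(\mathbf x)-\overline{\Omega(\mathbf x')}}{\Omega(\mathbf x)-\Omega(\mathbf x')}\right|\,d\mathbf x\,d\mathbf x' .
\end{equation}
\end{thm}

Since $\cX_N$ is linear in $\phi$, this gives joint convergence for any finite set of test functions. In other words, $\sqrt\pi\,(h-\E h)$ converges to the pullback by $\Omega$ of the Dirichlet Gaussian free field on $\HH$. The map $\Omega$ does not depend on $\Sigma$, and $\phi$ need not be supported in the liquid region.

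The proof realizes $\cX_N(\phi)$ as a perturbation of the initial data. Put $\nu=t-\sigma$, and define $\psi$ on $\Sigma$ by
\begin{equation}\label{psi}
\phi=\tfrac12\,\psi\,(1-L\sigma_x^2-R\sigma_y^2).
\end{equation}
Let $\sw$ solve $\Box^*\sw=0$ with $\sw=0$ and $\sw_t=\psi$ on $\Sigma$. Let $u$ solve $\Box u=0$, with data at $t=1$ chosen so that $\sD u=\sw$ and $\sD u_t=\sw_t$ there. Since $\sD\Box=\Box^*\sD$, we have $\sD u=\sw$ everywhere.

For small $s$, let $F^s$ have the Cauchy data of $F+su$ on $\Sigma$, and solve
$$F^s_{tt}-\log(e^{F^s_{xx}}+e^{F^s_{yy}})=F_{tt}-\log(e^{F_{xx}}+e^{F_{yy}})$$
near $\cP$. By (P2), this is a smooth family of smooth solutions on $\cP$. By \eqref{twoforms}, $F+su$ solves the same equation up to an error $O(s^2\sw^2)=O(s^2\nu^2)$. Hence
\begin{equation}\label{fourth}
F^s=F+su+O(s^2\nu^4).
\end{equation}
In particular $G=\partial_s^2F^s|_{s=0}$ is $O(\nu^4)$, and it solves $\Box G=LR\,\sw^2$.

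\subsection{The Gaussian limit}

\begin{lemma}\label{gauss}
$\cX_N(\phi)$ converges in law, with all exponential moments, to a centered Gaussian of variance $G(0)$.
\end{lemma}

\begin{proof}
Solving order by order, we find $v=N\sum_{m\le5}N^{-m}u^{(m)}(\cdot/N)$ with $\Box_Tv=O(N^{-7})$ on $Q_\kappa$. Here $u^{(0)}=u$, and the other terms have zero Cauchy data on $\Sigma$. The equation for $u^{(1)}$ is $\Box u^{(1)}=LR\,(\sD F^{(1)})\,\sw$. Its source vanishes on $\Sigma$, so $u^{(1)}=O(\nu^3)$. Therefore $w=Dv$ satisfies
\begin{equation}\label{wnear}
w=N^{-1}\sw(\cdot/N)+O(N^{-2}),\qquad w_f=N^{-2}\psi(f/N)\,(\tau_f-1)+O(N^{-3}),
\end{equation}
the second formula at active faces and their neighbors, where $\kappa=\mathbf k$. Let $\cY=\sum_f\rho_f(h)v_f$.

\smallskip
\emph{Step 1: $\cY$ is asymptotically Gaussian.} Fix a real $s$. We have $\E e^{s\cY}=Z_\kappa(U+sv)/T_0$. For any function $g$, the residual of $U+g$ in Lemma \ref{stab} is
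$$\Box_Tg-\big(\log(R_q+L_qe^{Dg})-L_qDg\big)=\Box_Tg-\tfrac12L_qR_q(Dg)^2+O(|Dg|^3).$$
Take $g=sv+\frac12s^2G(\cdot/N)+N^{-1}G^{(1)}(\cdot/N)$. The residual has an expansion with smooth coefficients that starts at order $N^{-2}$. That term vanishes because $\Box G=LR\,\sw^2$. We cancel the term of order $N^{-3}$ by solving a linear wave equation for $G^{(1)}$, with zero Cauchy data on $\Sigma$. The residual is then $O(N^{-4})$. Since $G=O(\nu^4)$ and $G^{(1)}=O(\nu^2)$, we have $g-sv=O(N^{-3})$ at the active faces and their neighbors. The two bounds of Lemma \ref{stab} give
$$\log\E e^{s\cY}=s\,v(0)+\tfrac12s^2G(0)+O(1/N).$$
So $\cY-v(0)$ converges, with all exponential moments, to a centered Gaussian of variance $G(0)$. Its mean tends to zero, and hence the same convergence holds for $\cY-\E\cY$.

\smallskip
\emph{Step 2: comparison with $\cX_N(\phi)$.} Now let $g=h-\E h$. Call a functional of $g$ \emph{negligible} if it has the form $\sum_fO(N^{-3})g_f+\sum_eO(N^{-2})\nabla_eg$ with deterministic coefficients. Such a functional is bounded, since $|g|\le CN$ and $|\nabla_eg|\le1$. By the Poincar\'e inequality it is at most $CN^{-1}\|\nabla g\|$. So its variance is $O(1/N)$ by Lemma \ref{variance}. We write $\simeq$ for equality up to negligible terms.

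By \eqref{tilt}, \eqref{green} and $\Box_T^*w=D\Box_Tv=O(N^{-7})$,
$$\cY-\E\cY=-\sum_f\chi_fg_f+O(N^{-3}).$$
For an edge $e$ of $\Z^2$, let $e_-$ and $e_+$ be its lower and upper endpoints on $\kappa$, and let $c_e=c_{e_-e_+}$. The four weights $c_e$ at a face sum to $2+O(1/N)$, and $w_f=O(N^{-2})$. Therefore
$$-\sum_f\chi_fg_f\simeq\sum_ec_e\Big(w_{e_+}g_{e_-}-\tfrac12w_{e_-}g_{e_-}-\tfrac12w_{e_+}g_{e_+}\Big)\simeq\frac1{2N^2}\sum_ec_e\,\psi\,(\tau_{e_+}-\tau_{e_-})\,g_{e_-} .$$
Along a horizontal edge, let $\nabla$ denote the increment from left to right. Then $\nabla\mathbf k=\pm1$ and $\nabla\tau=\nabla\mathbf k-\sigma_x+O(1/N)$. Hence
$$\tau_{e_+}-\tau_{e_-}=\nabla\mathbf k\,\nabla\tau=1-\sigma_x^2-\sigma_x\nabla\tau+O(1/N).$$
Replacing $g_{e_-}$ by the value of $g$ at the left endpoint is negligible. The term with $\nabla\tau$ is then negligible after a summation by parts, because $\tau$ is bounded. Vertical edges are treated in the same way. Thus
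$$-\sum_f\chi_fg_f\simeq\frac1{2N^2}\sum_f\psi\,\big(L(1-\sigma_x^2)+R(1-\sigma_y^2)\big)\,g_f=\cX_N(\phi),$$
by \eqref{psi}. So $\cX_N(\phi)-(\cY-\E\cY)$ is bounded and tends to zero in probability. This proves the lemma.
\end{proof}

\subsection{The covariance}
It remains to show that $G(0)$ equals \eqref{cov}. We mark with a superscript $s$ the objects of Section 4 attached to $F^s$. We write $\delta$ for $\partial_s|_{s=0}$ at a fixed point of $\R^3$.

\begin{lemma}\label{response}
We have $G(0)=\partial_s|_{s=0}\int_\Sigma\phi\,\hat\sh^s\,dx\,dy$.
\end{lemma}

\begin{proof}
Let $\triangle=\{(y,t):|y|\le t\le\sigma(0,y)\}$ in the plane $x=0$, and let $\sw^s=\partial_s\ell^s$. The function $G$ has zero Cauchy data on $\Sigma$. So d'Alembert's formula and \eqref{twoforms} give
$$G(0)=\frac12\iint_\triangle(G_{tt}-G_{yy})=\frac12\,\partial_s^2\Big|_{s=0}\iint_\triangle\log(1+e^{\ell^s})=\frac12\,\partial_s\Big|_{s=0}\iint_\triangle L^s\sw^s .$$
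Differentiating \eqref{Yeq} shows that $(\Box^s)^*\sw^s=0$ on $\cP$. By \eqref{fourth}, $\sw^s=\psi\nu+O(\nu^2)$ and $L^s=L$ on $\Sigma$.

Apply \eqref{weakeq} for $F^s$ to $\sw^s$ times a smooth cutoff in $\nu$ that tends to $\mathbf 1_{\nu<0}$. On $\cP$, the operator $(\Box^s)^*$ applied to this product converges weakly to the measure $-\psi(1-L\sigma_x^2-R\sigma_y^2)\,dx\,dy$ on $\Sigma$. By \eqref{psi} we get $2\int_\Sigma\phi\,\hat\sh^s=\iint_\triangle L^s\sw^s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{GFF}]
By Theorem \ref{cone} and the implicit function theorem, $S^s$ and $\zeta^s$ are smooth in $s$ on $\cL^s$. We have $\delta\alpha_1=\delta\alpha_3=LR\,\sw$. Differentiating \eqref{dS} gives, on $\cL$,
\begin{equation}\label{deltaS}
d(\delta S)=\delta\zeta\;\varpi-LR\,\sw\Big(\frac{dx_1}{\zeta+R}+\frac{dx_3}{\zeta-L}\Big)+u_{13}\,dx_0 .
\end{equation}

First evaluate \eqref{deltaS} along a ray, where $\varpi$ vanishes. We have
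$$\delta S=\partial_s\big|_{s=0}\big[S^s(\gamma^s(\omega,t))\big]-\lambda\big(\partial_s\gamma^s\big|_{s=0}\big)=O(t)$$
at the start of the ray. Taking imaginary parts and using \eqref{rays}, we get
\begin{equation}\label{deltah}
\delta\sh(\gamma(\omega,t))=-\frac1\pi\int_0^tLR\,\sw\;\frac{\im\zeta}{|\zeta|^2+LR}\;dt' .
\end{equation}
So $\delta\sh$ is bounded on $\cL$ and tends to zero on the light cone.

The same formula bounds $\partial_s\sh^s$ on $\cL^s$ for all small $s$. At a fixed point, $\sh^s$ is continuous in $s$ by the uniqueness in Lemma \ref{weak}, and outside $\cL^s$ it takes one of the values \eqref{corners}. Hence $\sh^s$ is uniformly Lipschitz in $s$, and $\delta\sh=0$ outside $\overline\cL$. Lemma \ref{response} and dominated convergence give
\begin{equation}\label{pairing}
G(0)=\int_{\cL_\sigma}\phi\,\delta\sh\,dx\,dy .
\end{equation}

Next restrict \eqref{deltaS} to $\Sigma$, where $\sw=0$. By \eqref{holo} and $\varpi(\cV)=0$, the restriction of $\varpi$ is a multiple of $d\omega$. So
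$$\vartheta=d(\delta S)-u_{13}\,dx_0$$
is a form of type $(1,0)$ in the coordinate $\omega=\Omega$. Its imaginary part is $-\pi\,d(\delta\sh)$. It follows that
$$d\re\vartheta=\pi\,(\partial_\xi^2+\partial_\eta^2)\,\delta\sh\;d\xi\wedge d\eta .$$
On the other hand, \eqref{theta} gives $d\re\vartheta=-du_{13}\wedge dx_0=\delta\theta\wedge dx_0$. On $\Sigma$ we have
\begin{gather*}
\delta\theta=\psi\,\big(R(1-\sigma_y)\,dx_1-L(1-\sigma_x)\,dx_3\big),\\
dx_1\wedge dx_0=-\tfrac12(1+\sigma_y)\,dx\wedge dy,\qquad dx_3\wedge dx_0=\tfrac12(1+\sigma_x)\,dx\wedge dy .
\end{gather*}
By \eqref{psi}, $\delta\theta\wedge dx_0=-\phi\,dx\wedge dy$. Therefore
$$-(\partial_\xi^2+\partial_\eta^2)\,\delta\sh\;d\xi\wedge d\eta=\frac1\pi\,\phi\,dx\wedge dy .$$
The right side is a smooth two-form on the closed disc $\HH\cup\hat\R$, and $\delta\sh$ vanishes on $\hat\R$ by \eqref{deltah}. Hence
$$\delta\sh(\mathbf x)=\frac1{2\pi^2}\int_{\cL_\sigma}\log\left|\frac{\Omega(\mathbf x)-\overline{\Omega(\mathbf x')}}{\Omega(\mathbf x)-\Omega(\mathbf x')}\right|\phi(\mathbf x')\,d\mathbf x' .$$
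Together with \eqref{pairing} and Lemma \ref{gauss}, this proves the theorem.
\end{proof}

\begin{remark}
As a check, take $a=b=0$, $\sigma=1$, and $\phi=1$ on the diamond. Then $\sw=2(t-1)$ in $\cP$, and $G(0)=\int_0^1t(1-t)^2dt=\frac1{12}$. This agrees with the variance $N^4/12+O(N^3)$ of the volume, read off from its generating function $\prod_{k=0}^{N-1}(1+\mathsf q^{2k+1})^{N-k}$ in \cite{EKLP}.
\end{remark}

\section{Discussion/Conclusion}

For slowly varying solutions, the cone of \cite{DFV} is the light cone of the linearized $T$-system, and it is the phase boundary of the three-dimensional model of Theorem \ref{speyer}. Finding the arctic curve, the limit shape and the fluctuations reduces to solving one wave equation and one ordinary differential equation. The characteristic metrics of integrable dispersionless equations of this type are Einstein--Weyl \cite{FK}. Our half-plane of rays resembles the holomorphic discs used for such spaces in \cite{LM}, although we have not relied on that theory.

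The smoothness hypothesis can fail. In Example \ref{simple}, a steeply decreasing $a$ makes the lines cross inside $\cP$. We expect that rapid oscillations then develop in the solution of the $T$-system, and that new facets appear in the dimer model. We have proved nothing in that regime. The $2\times2$-periodic solutions of \cite{DFV}, which do have facets, are not slowly varying in our sense. A modulation theory around periodic solutions would be the natural framework for both.

Theorem \ref{GFF} gives the law of the fluctuations on each surface separately, and does not address their joint law on different surfaces. Finally, Lemma \ref{stab} uses only that $T_0$ is a positive Laurent polynomial with bounded exponents. The method should therefore be worth trying on other recurrences with this property, such as the cube recurrence.

\begin{thebibliography}{99}

\bibitem{ADPZ} K. Astala, E. Duse, I. Prause and X. Zhong, \emph{Dimer models and conformal structures}, arXiv:2004.02599.

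\bibitem{BB} T. Berggren and A. Borodin, \emph{Geometry of the doubly periodic Aztec dimer model}, arXiv:2306.07482.

\bibitem{BBG} T. Berggren, A. Borodin and T. George, \emph{Dimer models on astroidal zig-zag graphs}, arXiv:2605.03896.

\bibitem{BN} T. Berggren and M. Nicoletti, \emph{Gaussian free field and discrete Gaussians in periodic dimer models}, arXiv:2502.07241.

\bibitem{Bob} A. I. Bobenko and N. Bobenko, \emph{Dimers and M-curves: limit shapes from Riemann surfaces}, arXiv:2407.19462.

\bibitem{BF} A. Borodin and P. L. Ferrari, \emph{Anisotropic growth of random surfaces in $2+1$ dimensions}, Comm. Math. Phys. 325 (2014), 603--684.

\bibitem{BT} A. Borodin and F. Toninelli, \emph{Two-dimensional anisotropic KPZ growth and limit shapes}, J. Stat. Mech. (2018), 083205.

\bibitem{BGG} G. Borot, V. Gorin and A. Guionnet, \emph{Macroscopic asymptotics in discrete beta-ensembles and random tilings}, arXiv:2601.16377.

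\bibitem{BPW} M. Bousquet-M\'elou, J. Propp and J. West, \emph{Perfect matchings for the three-term Gale--Robinson sequences}, Electron. J. Combin. 16 (2009), R125.

\bibitem{BdT} C. Boutillier and B. de Tili\`ere, \emph{Fock's dimer model on the Aztec diamond}, arXiv:2405.20284.

\bibitem{BG} A. Bufetov and V. Gorin, \emph{Fluctuations of particle systems determined by Schur generating functions}, Adv. Math. 338 (2018), 702--781.

\bibitem{BPZ} A. Bufetov, L. Petrov and P. Zografos, \emph{Domino tilings of the Aztec diamond in random environment and Schur generating functions}, arXiv:2507.08560.

\bibitem{CR} D. Chelkak and S. Ramassamy, \emph{Fluctuations in the Aztec diamonds via a space-like maximal surface in Minkowski 3-space}, arXiv:2002.07540.

\bibitem{CJY} S. Chhita, K. Johansson and B. Young, \emph{Asymptotic domino statistics in the Aztec diamond}, Ann. Appl. Probab. 25 (2015), 1232--1278.

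\bibitem{CT} S. Chhita and F. Toninelli, \emph{The domino shuffling algorithm and anisotropic KPZ stochastic growth}, arXiv:1906.07231.

\bibitem{CKP} H. Cohn, R. Kenyon and J. Propp, \emph{A variational principle for domino tilings}, J. Amer. Math. Soc. 14 (2001), 297--346.

\bibitem{DFS} P. Di Francesco and R. Soto-Garrido, \emph{Arctic curves of the octahedron equation}, arXiv:1402.4493.

\bibitem{DFV} P. Di Francesco and H. T. Vu, \emph{Arctic curves of the $T$-system with slanted initial data}, arXiv:2403.02479.

\bibitem{DVP} M. Duits and R. Van Peski, \emph{The Gamma-disordered Aztec diamond}, arXiv:2512.03033.

\bibitem{EKLP} N. Elkies, G. Kuperberg, M. Larsen and J. Propp, \emph{Alternating-sign matrices and domino tilings I, II}, J. Algebraic Combin. 1 (1992), 111--132 and 219--234.

\bibitem{FK} E. Ferapontov and B. Kruglikov, \emph{Dispersionless integrable systems in 3D and Einstein--Weyl geometry}, arXiv:1208.2728.

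\bibitem{Hor} L. H\"ormander, \emph{Lectures on Nonlinear Hyperbolic Differential Equations}, Springer, 1997.

\bibitem{Hua} J. Huang, \emph{Height fluctuation for lozenge tilings of polygons}, arXiv:2609.04789.

\bibitem{JPS} W. Jockusch, J. Propp and P. Shor, \emph{Random domino tilings and the arctic circle theorem}, arXiv:math/9801068.

\bibitem{Joh98} K. Johansson, \emph{On fluctuations of eigenvalues of random Hermitian matrices}, Duke Math. J. 91 (1998), 151--204.

\bibitem{Joh05} K. Johansson, \emph{The arctic circle boundary and the Airy process}, Ann. Probab. 33 (2005), 1--30.

\bibitem{KO} R. Kenyon and A. Okounkov, \emph{Limit shapes and the complex Burgers equation}, Acta Math. 199 (2007), 263--302.

\bibitem{LM} C. LeBrun and L. J. Mason, \emph{The Einstein--Weyl equations, scattering maps, and holomorphic disks}, Math. Res. Lett. 16 (2009), 291--301.

\bibitem{LZ} T. Lyons and W. Zheng, \emph{A crossing estimate for the canonical process on a Dirichlet space and a tightness result}, Ast\'erisque 157--158 (1988), 249--271.

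\bibitem{Pro} J. Propp, \emph{Generalized domino-shuffling}, Theoret. Comput. Sci. 303 (2003), 267--301.

\bibitem{Spe} D. Speyer, \emph{Perfect matchings and the octahedron recurrence}, J. Algebraic Combin. 25 (2007), 309--348.

\bibitem{Ste} J.-M. St\'ephan, \emph{Two dimensional inhomogeneous classical systems at criticality}, arXiv:2608.02903.

\bibitem{Str} G. Strang, \emph{Accurate partial difference methods II. Non-linear problems}, Numer. Math. 6 (1964), 37--46.

\bibitem{TT} K. Takasaki and T. Takebe, \emph{Integrable hierarchies and dispersionless limit}, Rev. Math. Phys. 7 (1995), 743--808.

\bibitem{Vek} I. N. Vekua, \emph{Generalized Analytic Functions}, Pergamon Press, 1962.

\bibitem{Zha} X. Zhang, \emph{The domino shuffling height process and its hydrodynamic limit}, arXiv:1808.07409.

\end{thebibliography}

\end{document}
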